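\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\newcommand{\T}{\mathsf{T}_k}
\newcommand{\W}{\mathsf{W}_k}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Gb}{\overline{G}}
\newcommand{\rb}{\overline{r}}

\title{Failure of quantum unique ergodicity for mixing Anosov flows in Berezin-Toeplitz quantization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a polarized K\"ahler surface and a hypersurface $\Sigma$ in it on which every defining Hamiltonian generates an Anosov flow. For all these Hamiltonians, along an explicit sequence of levels $k$, we describe the quantum spectrum in a band of width $O(1/\log k)$. At this scale the Gutzwiller trace formula looks like that of a periodic flow, and the Weyl remainder is at least of order $k/\log k$. Whenever the flow is mixing, in which case it is exponentially mixing, quantum unique ergodicity fails for every eigenbasis. For an open set of defining Hamiltonians, many eigenfunctions have nearly all their mass close to one hyperbolic closed orbit. The conclusions are stable under arbitrary self-adjoint perturbations of norm $o(1/\log k)$.
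\end{abstract}

\section{Introduction}

Let $(A,h)$ be a positive Hermitian line bundle on a compact complex manifold $M$. If $h=e^{-\varphi}$ in a local holomorphic frame, the symplectic form is $2\omega=i\partial\overline\partial\varphi$, and we put $\Delta=\sum\varphi^{i\bar j}\partial_i\overline\partial_j$. As usual, $H^0(M,A^{\otimes k})$ is identified with the $k$-th component $H(X)_k$ of the Hardy space of the dual circle bundle. We write $\Pi_k$ for the orthogonal projector onto it, and $\T(b)=\Pi_k\,b\,\Pi_k$ for the Toeplitz operator with symbol $b$.

A real Hamiltonian $f$, with vector field $\upsilon_f$, has two customary first order quantizations. One is $k\,\T(f)$. The other is the compression $T(f)_k=\Pi_k\,i\widetilde\upsilon_f\,\Pi_k$ of the contact lift of $\upsilon_f$, which equals $\T(kf-\Delta f)$ by Tuynman's formula \cite{T}. Their mean $\T(kf-\frac12\Delta f)$ plays the role of the Weyl quantization.

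The Gutzwiller trace formula describes the eigenvalues of these operators in bands of width $O(1)$. In this setting it is due to Borthwick, Paul and Uribe \cite{BPU}. For holomorphic flows, Paoletti \cite{P} derived it from local scaling asymptotics, with a view to two questions: how do the eigenvalues cluster, and where do the eigenfunctions concentrate? General flows were later treated in \cite{ZZ}, \cite{I} and \cite{CL}. For hyperbolic dynamics and long times, see \cite{F} and \cite{Mo}.

Both questions are hardest when the flow on the energy level is Anosov. For the Laplacian in negative curvature, the Weyl remainder is known to gain a logarithm \cite{Be}, and is expected to be much smaller. The quantum unique ergodicity conjecture \cite{RS} predicts that all eigenfunctions equidistribute. The general results in this direction are entropy bounds \cite{A}, \cite{R} and, on surfaces, full support of the limit measures \cite{DJN}; see the survey \cite{N}. It is natural to ask whether the expected behavior follows from hyperbolicity and rapid mixing of the flow.

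Hassell's counterexample to quantum unique ergodicity \cite{Ha} is not uniformly hyperbolic. The uniformly hyperbolic counterexamples in the literature are, to our knowledge, maps \cite{FND}, \cite{AN}, \cite{K}. The closest to this work is that of Faure, Nonnenmacher and De Bi\`evre \cite{FND}. For special values of Planck's constant a quantum cat map has very large eigenspaces, and suitably chosen vectors in them put half of their mass on a periodic orbit. One may suspend such a map, but the resulting flow is not mixing. The phenomenon also depends on the choice of eigenbasis, since the Hecke eigenbases of \cite{KR} equidistribute. For general flows with a hyperbolic closed orbit, concentration is known for quasimodes of logarithmic width \cite{EN}.

We show that hyperbolicity and exponential mixing of an autonomous Hamiltonian flow imply neither quantum unique ergodicity nor an improvement of the logarithmic Weyl remainder. On the hypersurface that we construct, mixing actually \emph{forces} quantum unique ergodicity to fail, with no choice of eigenbasis involved.

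We consider the following class of operators.

\begin{defn}\label{defn:adm}
Let $0$ be a regular value of $f$. An \emph{admissible quantization} of $f$ is a sequence of self-adjoint operators on $H(X)_k$ of the form
$$
T_k=\T\big(kf-\tfrac12\Delta f+q\big)+R_k ,
$$
where $q\in\mathcal C^\infty(M,\mathbb R)$ vanishes on $f^{-1}(0)$ and $\|R_k\|=o(1/\log k)$. Its eigenvalues, repeated with multiplicity, are denoted by $\lambda_{kj}$.
\end{defn}

In other words, the subprincipal symbol vanishes on the energy level. If $\Delta f=0$ on $f^{-1}(0)$, then both $k\,\T(f)$ and $T(f)_k$ are admissible.

From now on $M$ is the blow-up of $\mathbb P^2$ at the nine base points of the Hesse pencil of cubics. In \S\ref{sec:surface} we construct a positive line bundle $(A,h)$ on $M$ and a function $f_0\in\mathcal C^\infty(M)$, having $0$ as a regular value, such that
$$
\Sigma:=f_0^{-1}(0)=(\mathbb R\times\mathbb T^2)\big/\big((t+1,x)\sim(t,Lx)\big),
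\qquad \upsilon_{f_0}|_\Sigma=\pm\,\partial_t .
$$
Here $\mathbb T^2=\mathbb R^2/\mathbb Z^2$ and $L\in SL_2(\mathbb Z)$ is hyperbolic. Up to sign, every Hamiltonian whose zero set is regular and equal to $\Sigma$ is of the following kind.

\begin{defn}
A \emph{defining Hamiltonian} is a function $f=\rho f_0$, with $\rho\in\mathcal C^\infty(M)$ positive. Its \emph{return time} and \emph{mean return time} are
$$
r(x)=\int_0^1\frac{\dd t}{\rho(t,x)},\qquad \rb=\int_{\mathbb T^2}r(x)\,\dd x .
$$
If $\gamma\subset\Sigma$ is a closed orbit, $r_\gamma$ is the average of $r$ over the corresponding periodic orbit of $L$.
\end{defn}

On $\Sigma$ we have $\upsilon_f=\pm\rho\,\partial_t$, so the flow is Anosov. Its Liouville probability measure is $\mu_f=\dd t\,\dd x/(\rb\rho)$, whence
\begin{equation}\label{eqn:liouville}
\int_\Sigma\rho\,\dd\mu_f=1/\rb .
\end{equation}
Unless $r$ is cohomologous to a constant, the flow is exponentially mixing (Lemma \ref{lem:mixing}). Thus mixing holds for an open and dense set of defining Hamiltonians. Moreover, every smooth positive function on $\Sigma$ extends to a $\rho$ for which $\Delta f=0$ on $\Sigma$. So each of these flows is also covered by the operators $k\,\T(f)$ and $T(f)_k$.

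\begin{defn}\label{defn:K}
Let $\kappa$ be the eigenvalue of $L$ with $|\kappa|>1$, and consider the integers $u_n=(\kappa^n-\kappa^{-n})/(\kappa-\kappa^{-1})$. Let $\mathcal K$ be the set of levels $k=|u_n|/12$, where $n\ge1$ and $12\mid u_n$. For such $k$ put
$$
P=2n=\frac{2\log k}{\log|\kappa|}+O(1).
$$
\end{defn}

The set $\mathcal K$ is infinite, because $u_0=0$ and $(u_n)$ is periodic modulo $12$. In the statements below $k\to+\infty$ in $\mathcal K$. The first is a trace formula for bands of width $O(1/\log k)$. We write $\widehat\chi(\lambda)=\int e^{-i\lambda t}\chi(t)\,\dd t$.

\begin{thm}\label{thm:trace}
There are real numbers $\vartheta_k$, $k\in\mathcal K$, with the following property. Let $T_k$ be an admissible quantization of a defining Hamiltonian, and put $\sigma_k=P\,\rb$. If $\widehat\chi\in\mathcal C_0^\infty(\mathbb R)$, then
$$
\sum_j\widehat\chi(-\sigma_k\lambda_{kj})
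=\frac{6k}{P}\left[\,\sum_{l\in\mathbb Z}e^{2\pi i l\vartheta_k}\chi(l)+o(1)\right].
$$
\end{thm}

The term $l=0$ is Weyl's. The other terms are just as large, and they have the form produced by a flow all of whose orbits close up at time $\sigma_k$. The eigenvalues, whose mean spacing is of order $1/k$, thus gather in clusters at mutual distance $2\pi/\sigma_k$.

\begin{cor}\label{cor:weyl}
In the situation of Theorem \ref{thm:trace}, let $\mathcal N_k(\lambda)=\#\{j:\lambda_{kj}\le\lambda\}$. For any functions $\mathcal W_k$ on $[-1,1]$ with Lipschitz constant $O(k)$, such as the smooth Weyl approximations,
$$
\sup_{[-1,1]}|\mathcal N_k-\mathcal W_k|\ge(3-o(1))\,\frac kP .
$$
In addition, for some $c>0$ and all large $k\in\mathcal K$, there is an interval of length $c/\log k$ in $[-1,1]$ which contains no eigenvalue.
\end{cor}

The order $k/\log k$ is that of B\'erard's upper bound for negatively curved surfaces \cite{Be}. The next theorem concerns a minority of eigenvalues lying between the clusters.

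\begin{thm}\label{thm:que}
Let $T_k$ be an admissible quantization of a defining Hamiltonian $f=\rho f_0$. Fix a closed orbit $\gamma\subset\Sigma$ and $\alpha\in(0,1/4)$. There are $c,C>0$ and, for large $k\in\mathcal K$, intervals $I_k\subset(0,C/\log k)$ such that:
\begin{enumerate}
\item $I_k$ contains at least $c\,k^{1-2\alpha}/\log k$ eigenvalues of $T_k$;
\item uniformly over the unit vectors $\psi$ in the spectral subspace of $I_k$,
$$
\int_M\rho\,|\psi|^2\,\dd V_M\le\frac1{(1-\alpha)\,\rb+\alpha\,r_\gamma}+o(1).
$$
\end{enumerate}
\end{thm}

By Lemma \ref{lem:mixing}, the flow is mixing exactly when $r_\gamma>\rb$ for some $\gamma$. Taking $\alpha$ small and comparing with (\ref{eqn:liouville}), we obtain our main conclusion.

\begin{cor}\label{cor:que}
Let $f$ be any defining Hamiltonian whose flow on $\Sigma$ is mixing, and $T_k$ any admissible quantization of $f$. For every $\epsilon>0$ there are $c,C>0$ such that, for large $k\in\mathcal K$, every orthonormal eigenbasis $(e_{kj})$ of $T_k$ has at least $k^{1-\epsilon}$ elements with
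$$
|\lambda_{kj}|\le\frac C{\log k},\qquad
\int_M\rho\,|e_{kj}|^2\,\dd V_M\le\int_\Sigma\rho\,\dd\mu_f-c .
$$
In particular, quantum unique ergodicity fails at the energy level $\Sigma$.
\end{cor}

The whole band $|\lambda|\le C/\log k$ contains only $O(k/\log k)$ eigenvalues. Note also that $R_k$ in Definition \ref{defn:adm} is arbitrary, and may be far larger than the mean spacing. So equidistribution is not restored by making the spectrum simple, or by adding a random matrix of norm $o(1/\log k)$.

For cat maps, periodic orbits carry at most half of the mass of a quantum limit \cite{FN}. In our examples a thin tube around one closed orbit can carry nearly all the mass.

\begin{thm}\label{thm:tube}
Let $\gamma\subset\Sigma$ be a closed orbit, $\epsilon\in(0,1)$, and $V\subset M$ any sufficiently small open neighborhood of $\gamma$. There is a non-empty set of defining Hamiltonians, open for the uniform norm of $\rho|_\Sigma$, for which:
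\begin{enumerate}
\item the flow on $\Sigma$ is exponentially mixing, and $\mu_f(V\cap\Sigma)<\epsilon$;
\item for every admissible quantization and all large $k\in\mathcal K$, every orthonormal eigenbasis has at least $k^{1/2}$ elements with $\lambda_{kj}=O(1/\log k)$ and $\int_V|e_{kj}|^2\,\dd V_M>1-\epsilon$.
\end{enumerate}
\end{thm}

In these examples the flow is slow along $\gamma$, so there is no conflict with entropy bounds such as \cite{R}.

Let us outline the argument. Near $\Sigma$, theta functions turn the eigenvalue problem into an ordinary differential system $-iu'=\lambda\,G(t)\,u$ of size $6k$, where $G$ quantizes $1/\rho$. The boundary condition is a quantum cat map, whose projective period divides $P$. Over one period, the matrices $G(t)$ commute up to an integrable error. We may therefore replace $G$ by its average $\Gb$, although $G-\Gb$ is not small. This gives the quantization rule
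$$
\lambda\approx\frac{2\pi\,(m+\vartheta_k)}{P\,a},\qquad m\in\mathbb Z,
$$
where $a$ runs through the eigenvalues of $\Gb$ on the $m$-th eigenspace of the cat map. Typical values of $a$ are close to $\rb$ and produce the clusters. Large deviations of $a$ produce eigenvalues between the clusters, and a virial identity detects them in the eigenfunctions.

Several ingredients are borrowed. Quantum cat maps are due to Hannay and Berry \cite{HB}, and their description by theta functions appears in \cite{Z}. The short periods, and the use of states localized at a periodic point, come from \cite{BD} and \cite{FND}. The reduction to a quantized return map follows the idea of \cite{Bo}, and the averaging is modeled on Weinstein's treatment of eigenvalue clusters \cite{We}.

We close with the limits of the result. The return map of $\Sigma$ is linear, the K\"ahler metric is adapted to $\Sigma$, and the set $\mathcal K$ is sparse. Moreover $\Sigma$ is not of contact type, since it contains a symplectic torus. The conjecture of \cite{RS} for Laplacians is therefore not decided here. What we show is that its analogue for general Hamiltonians is false, even for exponentially mixing Anosov flows with two degrees of freedom.

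\section{Preliminaries}

Remainders in operator identities are measured in operator norm. Constants are independent of $k$.

\subsection{Mixing and return times}

\begin{lem}\label{lem:mixing}
For a defining Hamiltonian, the following are equivalent:
(a) the flow on $\Sigma$ is mixing for $\mu_f$;
(b) it is exponentially mixing;
(c) $r$ is not cohomologous to a constant;
(d) $r_\gamma>\rb$ for some closed orbit $\gamma$.
\end{lem}

\begin{proof}
Clearly (b) implies (a), and (d) implies (c). A suspension with constant roof is not mixing, so (a) implies (c).

Assume (c). The pressure of $\beta r$ under $L$ is then strictly convex in $\beta$, and its derivative is the mean of $r$ in the equilibrium state \cite[Ch.~4]{PP}. For $\beta=0$ this state is Lebesgue measure. Hence $r$ has mean greater than $\rb$ for some invariant measure. Periodic measures are dense among invariant ones \cite{Si}, and (d) follows.

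A transitive Anosov flow is either topologically mixing or a suspension with constant roof \cite{Pl}. In the second case it has a continuous eigenfunction with non-zero frequency, so $e^{icr}=v\circ L/v$ with $c\ne0$ and $v:\mathbb T^2\to S^1$ continuous. The homotopy class of $v$ is fixed by $L$, hence trivial, and taking logarithms contradicts (c). Finally, a topologically mixing $\mathcal C^\infty$ Anosov flow on a compact $3$-manifold is exponentially mixing for every equilibrium state of a H\"older potential \cite{TZ}. The smooth invariant measure $\mu_f$ is such a state, so (b) holds.
\end{proof}

\subsection{Toeplitz calculus}

We use two standard facts. First, for $a,b\in\mathcal C^\infty(M)$ one has \cite{BMS}, \cite{Ch}
\begin{equation}\label{eqn:product}
\T(a)\,\T(b)=\T\Big(ab-\frac1k\sum\varphi^{i\bar j}\,\partial_ia\,\overline\partial_jb\Big)+O(k^{-2}).
\end{equation}
Second, for large $k$ every smooth section $v$ of $A^{\otimes k}$ satisfies the Kodaira-H\"ormander estimate \cite[\S1.5]{MM}
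\begin{equation}\label{eqn:hormander}
\|v-\Pi_kv\|\le C\,\|\overline\partial v\| .
\end{equation}

Put $\W(a)=\T\big(a-\frac1{2k}\Delta a\big)$ and $Y\circ Z=\frac12(YZ+ZY)$. By (\ref{eqn:product}), $\W(a)\circ\W(b)=\W(ab)+O(k^{-2})$. Since $YZY=2\,Y\circ(Y\circ Z)-Y^2\circ Z$, it follows that
\begin{equation}\label{eqn:jordan}
\W(a)\,\W(b)\,\W(a)=\W(a^2b)+O(k^{-2}).
\end{equation}
For real $f$ and $\psi\in H(X)_k$ we have $\|f\psi\|^2=\langle\T(f^2)\psi,\psi\rangle$. Hence (\ref{eqn:product}) also gives
\begin{equation}\label{eqn:localize}
\|f\psi\|\le\|\W(f)\psi\|+Ck^{-1/2}\|\psi\| .
\end{equation}

\subsection{The surface and the energy level}\label{sec:surface}

Let $M\subset\mathbb P^2\times\mathbb P^1$ be the smooth surface
$y_0(z_0^3+z_1^3+z_2^3)+y_1z_0z_1z_2=0$, with projection $\varpi:M\to\mathbb P^1$. The smooth fibers form the universal elliptic curve with level $3$ structure, with a flex as origin \cite{AD}. That is, they lie over the four-punctured sphere $Y=\Gamma(3)\backslash\mathbb H$, and
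$$
\varpi^{-1}(Y)=(\Gamma(3)\ltimes\mathbb Z^2)\backslash(\mathbb H\times\mathbb C).
$$
For $(\tau,z)\in\mathbb H\times\mathbb C$ write $y=\Im\tau$ and $z=x_1\tau+x_2$, with $x=(x_1,x_2)$ real.

Let $\mathcal J$ be the line bundle on $\varpi^{-1}(Y)$ whose sections transform as Jacobi forms of weight $0$ and index $3$ \cite{EZ}. It has the invariant metric $|\Phi|^2e^{-12\pi yx_1^2}$, with curvature form
$$
i\partial\overline\partial\big(12\pi yx_1^2\big)=12\pi\,\dd x_2\wedge\dd x_1 .
$$
On every smooth fiber, both $\mathcal J$ and $A_0=\mathcal O_{\mathbb P^2}(2)|_M$ are the bundle of six times the origin. They therefore differ by the pull-back of a holomorphic line bundle on $Y$, which is trivial because $Y$ is open. So we may identify $A_0$ with $\mathcal J$ over $Y$.

Choose a simple closed geodesic in $Y$, of length $l_0$, separating two cusps from the other two. A collar around it is parametrized by
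$$
w=t+is,\quad |s|<4s_0,\qquad \tau(w)=g_0\cdot\big(ie^{l_0w}\big),
$$
with $s_0$ small and $g_0\in SL_2(\mathbb R)$. The translation $w\mapsto w+1$ corresponds to a hyperbolic element of $\Gamma(3)$, whose transpose we call $L$. Let $\Omega\subset M$ be the preimage of the collar. It has coordinates $(t,s,x)$, with $(t+1,s,x)\sim(t,s,Lx)$. Note that
\begin{equation}\label{eqn:collar}
y/|\tau'(w)|=\cos(l_0s)/l_0 .
\end{equation}

Interpolate between the logarithms of the metric of $\mathcal J$ and of the Fubini-Study metric of $A_0$, using a cut-off in $\mathcal C_0^\infty(Y)$ equal to $1$ on the collar. This gives a metric on $A_0$ which is that of $\mathcal J$ on $\Omega$, and whose curvature is positive on $\ker\dd\varpi$. Next, extend $\dd t\wedge\dd s$ from the collar to an area form on $\mathbb P^1$ of total mass in $2\pi\mathbb N$. It is the curvature form of a Hermitian line bundle $F$. By compactness,
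$$
A=A_0\otimes\varpi^*F^{\otimes\ell}
$$
has positive curvature for a large integer $\ell$, which we fix. On $\Omega$,
$$
2\omega=\ell\,\dd t\wedge\dd s+12\pi\,\dd x_2\wedge\dd x_1 .
$$

The geodesic separates $\mathbb P^1$. Hence the function $-\ell s$ extends from $\Omega$ to a smooth function $f_0$ on $M$ whose zero set is $\Sigma=\{s=0\}$. On $\Omega$ we have $\upsilon_{f_0}=\pm\partial_t$, and $\Delta f_0=0$ because $s$ is pluriharmonic. The curves $x=\mathrm{const}$ are holomorphic, so the gradient of $f_0$ is proportional to $\partial_s$. Therefore $\Delta(\rho f_0)=0$ on $\Sigma$ whenever $\partial_s\rho=0$ there, as claimed in the Introduction.

\subsection{Theta functions and the quantum cat map}

Put $N=6k$. The holomorphic sections of $\mathcal J^{\otimes k}$ on a fiber have the basis \cite[\S5]{EZ}
$$
\theta_p(\tau,z)=\sum_{j\equiv p\ (N)}e^{\pi i\tau j^2/N+2\pi ijz},\qquad p\in\mathbb Z/N .
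$$
We have $e^{\pi iN\tau x_1^2}\theta_p=\sum_je^{\pi iN\tau(x_1+j/N)^2+2\pi ijx_2}$. Integrating in $x_2$ and unfolding in $x_1$ leaves a Gaussian integral, and for $\xi\in\mathbb Z^2$ one finds
\begin{equation}\label{eqn:theta}
\int_{\mathbb T^2}e^{2\pi i\xi\cdot x}\,\theta_p\,\overline{\theta_{p'}}\,e^{-2\pi Nyx_1^2}\,\dd x
=\frac{e^{-\pi|\xi_1-\xi_2\tau|^2/(2Ny)}}{\sqrt{2Ny}}\;\langle W(\xi)\mathbf v_p,\mathbf v_{p'}\rangle .
\end{equation}
Here $(\mathbf v_p)$ is the standard basis of $\mathbb C^N$, and
$W(\xi)\mathbf v_p=e^{-\pi i\xi_1(2p+\xi_2)/N}\,\mathbf v_{p+\xi_2}$.
The unitary matrix $W(\xi)$ depends only on $\xi$ modulo $2N$, and
\begin{equation}\label{eqn:weyl}
W(\xi)\,W(\eta)=e^{-\pi i(\xi_1\eta_2-\xi_2\eta_1)/N}\,W(\xi+\eta).
\end{equation}
As $\xi$ runs through representatives of $(\mathbb Z/N)^2$, the $W(\xi)$ form an orthogonal basis of $\mathrm{End}(\mathbb C^N)$ for the Hilbert-Schmidt product. For $a=\sum\widehat a(\xi)\,e^{2\pi i\xi\cdot x}\in\mathcal C^\infty(\mathbb T^2)$, set $\Op(a)=\sum\widehat a(\xi)\,W(\xi)$.

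Since $i\partial\overline\partial s^2=\dd t\wedge\dd s$, the bundle $F$ has a holomorphic frame $\mathbf f$ on the strip $|s|<4s_0$ with $|\mathbf f|^2=e^{-s^2}$. Put
$$
\Xi_p=c_k\,\tau'(w)^{1/4}\,\theta_p(\tau(w),z)\otimes\mathbf f^{\otimes k\ell},
\qquad \varsigma(s)=\cos(l_0s)^{-1/2}.
$$
By (\ref{eqn:collar}) and (\ref{eqn:theta}), the $\Xi_p$ are orthogonal on each fiber, with a common square norm proportional to $\varsigma(s)\,e^{-k\ell s^2}$. This does not depend on $t$. The deck transformation therefore acts on the frame $(\Xi_p)$ by a matrix which is holomorphic and unitary, hence constant.

Thus there is a unitary matrix $U$ such that the fiberwise holomorphic sections of $A^{\otimes k}$ on $\Omega$ are the sums $\psi=\sum h_p(w)\,\Xi_p$ whose \emph{coefficient vector} $\mathbf h=(h_p)$ satisfies $\mathbf h(w+1)=U\,\mathbf h(w)$. The section $\psi$ is holomorphic if and only if $\mathbf h$ is. We choose $c_k$ so that
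\begin{equation}\label{eqn:norm}
\int_\Omega|\psi|^2\,\dd V_M=\int_0^1\!\!\int|\mathbf h(t+is)|^2\,\varsigma(s)\,e^{-k\ell s^2}\,\dd s\,\dd t .
\end{equation}

By (\ref{eqn:theta}), the compression of $e^{2\pi i\xi\cdot x}$ to the span of the $\Xi_p$ on a fiber is a positive multiple of $W(\xi)$. Comparing the fibers over $w$ and $w+1$ gives the exact Egorov relation
\begin{equation}\label{eqn:egorov}
U\,W(\xi)\,U^{-1}=W(L_*\xi),\qquad L_*=L^{\top}.
\end{equation}
Equation (\ref{eqn:theta}) also shows that the fiberwise compression of $b\in\mathcal C^\infty(M)$ is
\begin{equation}\label{eqn:fiber}
\Op\big(b(t,s,\cdot)\big)+O(k^{-1}),
\end{equation}
uniformly for $0\le t\le1$, and hence for all $t$ by (\ref{eqn:egorov}).

\subsection{Reduction to the circle}

Let $\mathcal L_k$ be the space of $u\in L^2_{\mathrm{loc}}(\mathbb R,\mathbb C^N)$ with $u(t+1)=U\,u(t)$, with the norm of $L^2(0,1)$. The operator $D=-i\,\dd/\dd t$ is self-adjoint on $\mathcal L_k$. Its eigenfunctions are $e^{i\nu t}v$ with $Uv=e^{i\nu}v$. For $b\in\mathcal C^\infty(M)$, we also write $\Op(b)$ for multiplication by $\Op(b(t,0,\cdot))$ on $\mathcal L_k$. Finally, set
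$$
H_k=k\,\W(f_0).
$$

\begin{prop}\label{prop:reduction}
There are maps $\mathcal I_k:\mathcal L_k\to H(X)_k$, of norm at most $1$, such that:
\begin{enumerate}
\item $H_k\,\mathcal I_k=\mathcal I_k\,D+O(k^{-1/4})$;
\item $\T(b)\,\mathcal I_k=\mathcal I_k\,\Op(b)+O(k^{-1/4})$ for each $b\in\mathcal C^\infty(M)$;
\item for $u$ in the domain of $D$ and $\psi\in H(X)_k$,
\begin{align*}
\|\mathcal I_ku\|&\ge\|u\|-Ck^{-1/4}\big(\|u\|+\|Du\|\big),\\
\|\mathcal I_k^*\psi\|&\ge\|\psi\|-Ck^{-1/4}\big(\|\psi\|+\|H_k\psi\|\big).
\end{align*}
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\varrho\in\mathcal C_0^\infty((-3,3),[0,1])$ equal to $1$ on $[-2,2]$, and put $\varrho_0(s)=\varrho(s/s_0)$. Let $Z_\nu$ be the mass of the measure
$$
\varrho_0(s)\,\varsigma(s)\,e^{-2\nu s-k\ell s^2}\,\dd s,
$$
and let $\langle\cdot\rangle_\nu$ be the mean with respect to it. The Gaussian factor is centered at $-\nu/(k\ell)$ and has width of order $k^{-1/2}$.

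For $u=\sum_\nu e^{i\nu t}u_\nu\in\mathcal L_k$, let $\widetilde u$ be the section, supported in $\Omega$, with coefficient vector
$$
\varrho_0(s)\sum_{|\nu|\le k\ell s_0}Z_\nu^{-1/2}\,e^{i\nu w}\,u_\nu .
$$
Set $\mathcal Eu=\Pi_k\widetilde u$ and
$$
\mathcal I_k=\mathcal E\,\varrho(k^{-1/4}D).
$$
The modes are orthogonal for (\ref{eqn:norm}), so $\|\widetilde u\|\le\|u\|$. They are centered in $|s|\le s_0$, while $\varrho_0=1$ for $|s|\le2s_0$. Hence $\overline\partial\widetilde u=O(k^{-\infty})\|u\|$, and (\ref{eqn:hormander}) gives
\begin{equation}\label{eqn:almosthol}
\mathcal Eu=\widetilde u+O(k^{-\infty})\|u\| .
\end{equation}
For the same reason, $\mathcal E$ is isometric up to $O(k^{-\infty})$ on the modes $|\nu|\le k\ell s_0$. This proves the first inequality in 3.

\emph{Proof of 1.} Let $\psi\in H(X)_k$ have coefficient vector $\sum_\nu e^{i\nu w}h_\nu$ on $\Omega$. If $b$ depends only on $s$ in $\Omega$, then
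$$
\langle b\psi,\widetilde u\rangle=\sum_{|\nu|\le k\ell s_0}\langle b\rangle_\nu\,Z_\nu^{1/2}\,\langle h_\nu,u_\nu\rangle .
$$
Taking $b=1$ shows that $\mathcal E^*\psi$ has coefficients $Z_\nu^{1/2}h_\nu$, for $|\nu|\le k\ell s_0$. Now take for $b$ the symbol of $H_k$, which is $-k\ell s$ on $\Omega$. Using (\ref{eqn:almosthol}), we get
\begin{equation}\label{eqn:intertwine}
\mathcal E^*H_k=\widetilde D\,\mathcal E^*+O(k^{-\infty}),
\end{equation}
where $\widetilde D$ multiplies the mode $\nu$ by $\langle-k\ell s\rangle_\nu$. Integrating by parts, and using $\varsigma'(0)=0$, we find for $|\nu|\le k\ell s_0$
\begin{equation}\label{eqn:mean}
\langle-k\ell s\rangle_\nu
=\nu-\frac1{2Z_\nu}\int(\varrho_0\varsigma)'\,e^{-2\nu s-k\ell s^2}\,\dd s
=\nu+O\Big(k^{-1/2}+\frac{|\nu|}k\Big).
\end{equation}
Statement 1 follows from the adjoint of (\ref{eqn:intertwine}).

\emph{End of the proof of 3.} We have $\int\varrho_0|\psi|^2\,\dd V_M=\sum_\nu Z_\nu|h_\nu|^2$. If $|\nu|>k\ell s_0$, the Gaussian is centered outside $[-s_0,s_0]$, so $\langle s^2\rangle_\nu\ge c>0$. Moreover $1-\varrho_0\le Cf_0^2$ on $M$. Therefore
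$$
\|\psi\|^2-\|\mathcal E^*\psi\|^2\le C\,\|f_0\psi\|^2\le Ck^{-1}\big(\|\psi\|+\|H_k\psi\|\big)^2,
$$
by (\ref{eqn:localize}). Next, (\ref{eqn:intertwine}) and (\ref{eqn:mean}) give $\|D\mathcal E^*\psi\|\le C(\|\psi\|+\|H_k\psi\|)$. Applying $\varrho(k^{-1/4}D)$ to $\mathcal E^*\psi$ changes it by at most $k^{-1/4}\|D\mathcal E^*\psi\|$. The second inequality in 3 follows.

\emph{Proof of 2.} Let $\mathcal E_0u$ be the section with coefficient vector $Z_0^{-1/2}\varrho_0(s)\,u(t)$. Then $\|\mathcal E_0\|\le1$ and $\|s\,\mathcal E_0\|=O(k^{-1/2})$. The projector $\Pi_k$ factors through the fiberwise projection, so (\ref{eqn:fiber}) gives
$$
\Pi_k\,b\,\mathcal E_0=\Pi_k\,\mathcal E_0\,\Op(b)+O(k^{-1/2}).
$$
For $|\nu|\le3k^{1/4}$, rescaling $s$ by $k^{-1/2}$ shows that $\varrho_0\,(Z_\nu^{-1/2}e^{-\nu s}-Z_0^{-1/2})$ has norm $O(k^{-1/4})$ in $L^2(\varsigma e^{-k\ell s^2}\dd s)$. With (\ref{eqn:almosthol}), this yields
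$$
\mathcal I_k=\mathcal E_0\,\varrho(k^{-1/4}D)+O(k^{-1/4}).
$$
Finally $[D,\Op(b)]=-i\,\Op(\partial_tb)$ is uniformly bounded, so by Fourier inversion $[\varrho(k^{-1/4}D),\Op(b)]=O(k^{-1/4})$. These three relations imply 2.
\end{proof}

\subsection{Averaging over a short period}

From now on $k\in\mathcal K$, so that $2N=|u_n|\asymp|\kappa|^n$ and $P=2n$. The identity $L^n-L^{-n}=u_n(L-L^{-1})$ shows that $L^P\equiv I$ modulo $2N$. By (\ref{eqn:egorov}), $U^P$ commutes with every $W(\xi)$, so it is a scalar. This defines $\vartheta_k$ modulo $1$:
$$
U^P=e^{2\pi i\vartheta_k}.
$$
The spectrum of $PD$ is thus contained in $2\pi(\vartheta_k+\mathbb Z)$. The eigenspace for $2\pi(m+\vartheta_k)$ is identified with
$$
V_m=\ker\big(U-e^{i\nu_m}\big)\subset\mathbb C^N,\qquad\nu_m=2\pi(m+\vartheta_k)/P .
$$

Fix a defining Hamiltonian $f=\rho f_0$. Put $g=1/\rho$, and let $g_-$ and $g_+$ be the minimum and maximum of $g$ on $\Sigma$. The Hermitian matrices $G(t)=\Op(g(t,0,\cdot))$ satisfy $G(t+1)=U\,G(t)\,U^{-1}$, so they are $P$-periodic in $t$. Their average
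\begin{equation}\label{eqn:Gbar}
\Gb=\frac1P\int_0^PG(t)\,\dd t=\frac1P\sum_{-n<j\le n}\ \sum_\xi\widehat r(\xi)\,W(L_*^j\xi)
\end{equation}
commutes with $U$. It therefore acts on $\mathcal L_k$ and commutes with $D$. By (\ref{eqn:fiber}), its spectrum lies within $O(k^{-1})$ of $[g_-,g_+]$.

\begin{prop}\label{prop:average}
There is a uniformly bounded self-adjoint operator $S$ on $\mathcal L_k$, preserving the domain of $D$, such that
\begin{equation}\label{eqn:S}
[PD,S]=-i\,(G-\Gb),\qquad[S,G]=O(1/P),\qquad[S,\Gb]=O(1/P).
\end{equation}
Consequently, for $\Lambda\in\mathbb R$,
\begin{equation}\label{eqn:normalform}
e^{-i\Lambda S}\,(PD-\Lambda G)\,e^{i\Lambda S}=PD-\Lambda\Gb+O(\Lambda^2/P).
\end{equation}
\end{prop}

\begin{proof}
By (\ref{eqn:weyl}),
$$
\big\|[W(\xi),W(L_*^j\eta)]\big\|\le\frac{2\pi}N\,|\xi|\,|L_*^j\eta|\le C\,|\xi|\,|\eta|\,|\kappa|^{|j|-n}.
$$
Expanding $g$ in Fourier series and using (\ref{eqn:egorov}), we get $\|[G(t),G(t+t')]\|\le C|\kappa|^{|t'|-n}$. The interval $|t'|\le n$ is a full period. Hence
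\begin{equation}\label{eqn:commute}
\int_0^P\big\|[G(t),G(t')]\big\|\,\dd t'\le C\qquad(t\in\mathbb R).
\end{equation}
Let $S$ be multiplication by
$$
S(t)=\frac1P\int_0^P\Big(\frac{t'}P-1\Big)\,G(t+t')\,\dd t' .
$$
Then $S(t+1)=U\,S(t)\,U^{-1}$, and integration by parts gives $P\,S'(t)=G(t)-\Gb$. This is the first relation in (\ref{eqn:S}); the other two follow from (\ref{eqn:commute}). Finally,
$$
e^{-i\Lambda S}\,PD\,e^{i\Lambda S}=PD+\int_0^\Lambda e^{-i\Lambda'S}\,(G-\Gb)\,e^{i\Lambda'S}\,\dd\Lambda' ,
$$
and conjugation by $e^{i\Lambda'S}$ changes $G$ and $\Gb$ by $O(|\Lambda'|/P)$. This proves (\ref{eqn:normalform}).
\end{proof}

For a self-adjoint operator $K$ with discrete spectrum, let $\mathfrak n(K;\delta)$ be the number of its eigenvalues in $[-\delta,\delta]$. This is the largest dimension of a subspace on which $\|Ku\|\le\delta\|u\|$. Fix an admissible quantization $T_k$ of $f$, and put $B=\W(\rho^{1/2})$.

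\begin{prop}\label{prop:transfer}
For every $R>0$ there are $C\ge1$ and $\epsilon_k\to0$ such that, for large $k$, $|\Lambda|\le R$ and $0\le\delta\le1$,
\begin{align}
\mathfrak n(PT_k-\Lambda;\delta)&\le\mathfrak n(PD-\Lambda\Gb;\,C\delta+\epsilon_k),\label{eqn:upper}\\
\mathfrak n(PD-\Lambda\Gb;\delta)&\le\mathfrak n(PT_k-\Lambda;\,C\delta+\epsilon_k).\label{eqn:lower}
\end{align}
Moreover, if $\|(PT_k-\Lambda)\psi\|\le\delta\|\psi\|$, then $u=\mathcal I_k^*B\psi$ satisfies
\begin{equation}\label{eqn:forward}
\|u\|\ge(1-\epsilon_k)\,\|B\psi\|,\qquad\|(PD-\Lambda G)u\|\le(C\delta+\epsilon_k)\,\|u\| .
\end{equation}
\end{prop}

\begin{proof}
For large $k$, the operators $B$ and $B^{-1}$ are uniformly bounded. By (\ref{eqn:jordan}), $BH_kB=k\,\W(f)+O(k^{-1})$ and $B\,\T(g)\,B=1+O(k^{-1})$. Since $P\|R_k\|\to0$, we have
\begin{equation}\label{eqn:pencil}
PT_k-\Lambda=B\,\big(PH_k-\Lambda\T(g)\big)\,B+P\,\T(q)+o(1).
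\end{equation}
Suppose that $\|T_k\psi\|\le C\|\psi\|$ or that $\|H_kB\psi\|\le C\|\psi\|$. In both cases $\|\W(f)\psi\|\le Ck^{-1}\|\psi\|$. As $|q|\le C|f|$, (\ref{eqn:localize}) gives $\|\T(q)\psi\|\le Ck^{-1/2}\|\psi\|$. On such vectors the term $P\,\T(q)$ is absorbed in the $o(1)$.

Let $\|(PT_k-\Lambda)\psi\|\le\delta\|\psi\|$. By (\ref{eqn:pencil}),
$$
\big\|(PH_k-\Lambda\T(g))\,B\psi\big\|\le(C\delta+o(1))\,\|B\psi\|,
$$
and in particular $\|H_kB\psi\|\le C\|B\psi\|$. Now (\ref{eqn:forward}) follows from statement 3 of Proposition \ref{prop:reduction} and the adjoints of statements 1 and 2, because $Pk^{-1/4}\to0$. On a subspace of such vectors $\psi$, the map $\psi\mapsto e^{-i\Lambda S}\mathcal I_k^*B\psi$ is injective. So (\ref{eqn:normalform}) gives (\ref{eqn:upper}).

Conversely, let $\|(PD-\Lambda\Gb)v\|\le\delta\|v\|$, and put $u=e^{i\Lambda S}v$. By (\ref{eqn:normalform}), $\|(PD-\Lambda G)u\|\le(\delta+o(1))\|u\|$, so $\|Du\|\le C\|u\|$. Proposition \ref{prop:reduction} gives
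$$
\|\mathcal I_ku\|\ge(1-o(1))\|u\|,\qquad
\big\|(PH_k-\Lambda\T(g))\,\mathcal I_ku\big\|\le(\delta+o(1))\|u\| .
$$
Applying (\ref{eqn:pencil}) to $\psi=B^{-1}\mathcal I_ku$ proves (\ref{eqn:lower}).
\end{proof}

\subsection{The spectrum of the averaged return time}

\begin{prop}\label{prop:deviation}
Let $\gamma$ be a closed orbit, $\alpha\in[0,1/4)$, and $a=(1-\alpha)\,\rb+\alpha\,r_\gamma$. Let $\mathcal B=\{\eta\in\mathbb Z^2:|\eta|_\infty<N^\alpha\}$. There is a sequence $\epsilon_k'\to0$ such that, uniformly in $m$,
$$
\dim V_m=(1+o(1))\,\frac NP,\qquad
\mathfrak n\big((\Gb-a)|_{V_m};\,\epsilon_k'\big)\ge(1-o(1))\,\frac N{|\mathcal B|\,P}.
$$
\end{prop}

\begin{proof}
Let $x_0$ be a periodic point of $L$ corresponding to $\gamma$, and consider the quantized Dirichlet kernel
$$
Q=\sum_{\eta\in\mathcal B}e^{-2\pi i\eta\cdot x_0}\,W(\eta),\qquad
\|Q\|_\HS^2=N\,|\mathcal B|,\qquad\|Q\|\le|\mathcal B| .
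$$

\emph{Step 1.} We claim that
\begin{equation}\label{eqn:quasi}
\|(\Gb-a)\,Q\|_\HS=o\big(\|Q\|_\HS\big).
\end{equation}
Fix $\xi\in\mathbb Z^2\setminus\{0\}$. Both components of $\xi$ along the eigenlines of $L_*$ are non-zero. Hence
$$
|L_*^j\xi|\asymp|\kappa|^{|j|},\qquad|L_*^j\xi-L_*^{j'}\xi|\asymp|\kappa|^{\max(|j|,|j'|)}\quad(j\ne j').
$$
We split the average $P^{-1}\sum_{-n<j\le n}W(L_*^j\xi)\,Q$ into three parts.

If $|j|\le\alpha n-\sqrt n$, then $|L_*^j\xi|=o(N^\alpha)$. The translate $L_*^j\xi+\mathcal B$ differs from $\mathcal B$ in $o(|\mathcal B|)$ points, and the phases in (\ref{eqn:weyl}) are $1+O(N^{2\alpha-1})$. So, uniformly in these $j$ and in Hilbert-Schmidt norm,
$$
W(L_*^j\xi)\,Q=e^{2\pi i\,\xi\cdot L^jx_0}\,Q+o\big(\|Q\|_\HS\big).
$$
These indices form a fraction $\alpha+o(1)$ of the period.

If $\alpha n+\sqrt n\le|j|\le n-\sqrt n$, the translates $L_*^j\xi+\mathcal B$ are pairwise disjoint modulo $N$ for large $k$. The corresponding terms are orthogonal, and together they contribute at most $P^{-1/2}\|Q\|_\HS$.

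The remaining $O(\sqrt n)$ indices contribute $O(P^{-1/2})\|Q\|_\HS$.

Thus the average equals $\alpha\,c_\xi\,Q+o(\|Q\|_\HS)$, where $c_\xi$ is the mean of $e^{2\pi i\xi\cdot x}$ over the orbit of $x_0$. We now sum over $\xi$ in (\ref{eqn:Gbar}), by dominated convergence. Since $\widehat r(0)=\rb$ and $\sum_{\xi\ne0}\widehat r(\xi)\,c_\xi=r_\gamma-\rb$, we obtain (\ref{eqn:quasi}).

\emph{Step 2.} We show that (\ref{eqn:quasi}) persists in every $V_m$. For a unitary matrix $Z$, the number $|\mathrm{tr}\,Z|^2$ is the trace of conjugation by $Z$ on $\mathrm{End}(\mathbb C^N)$. Conjugation by $U^jW(\xi)$ sends $W(\eta)$ to a unimodular multiple of $W(L_*^j\eta)$. So for $0<|j|\le n$ and all $\xi$,
$$
\big|\mathrm{tr}\big(U^jW(\xi)\big)\big|^2\le\#\{\eta\in(\mathbb Z/N)^2:L_*^j\eta=\eta\}\le|\det(L^j-I)|\le CN .
$$
The projector onto $V_m$ is $\pi_m=P^{-1}\sum_{-n<j\le n}e^{-ij\nu_m}U^j$. Therefore, for any $Z=\sum z_\eta W(\eta)$,
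$$
\|\pi_mZ\|_\HS^2=\mathrm{tr}(\pi_mZZ^*)=\frac1P\,\|Z\|_\HS^2+O\Big(\sqrt N\,\big(\textstyle\sum|z_\eta|\big)^2\Big).
$$
The choice $Z=1$ gives the dimension of $V_m$. For $Z=Q$ and $Z=(\Gb-a)Q$ we have $\sum|z_\eta|\le C|\mathcal B|$. As $\alpha<1/4$, the remainder is then $o(N|\mathcal B|/P)$. Hence
$$
\|\pi_mQ\|_\HS^2=(1+o(1))\,\frac{N|\mathcal B|}P,\qquad
\|(\Gb-a)\,\pi_mQ\|_\HS^2\le(\epsilon_k')^4\,\frac{N|\mathcal B|}P,
$$
for some positive $\epsilon_k'\to0$ independent of $m$.

Let $\pi_m'$ be the spectral projector of $\Gb|_{V_m}$ for $[a-\epsilon_k',a+\epsilon_k']$. By Chebyshev's inequality,
$$
(1-o(1))\,\frac{N|\mathcal B|}P\le\|\pi_m'Q\|_\HS^2\le|\mathcal B|^2\,\mathrm{rank}(\pi_m'),
$$
which is the second assertion.
\end{proof}

\section{Proof of Theorem \ref{thm:trace}}

\begin{proof}[Proof of Theorem \ref{thm:trace}]
Put $\Lambda_m=2\pi(m+\vartheta_k)/\rb$, and fix $R>0$. The eigenvalues of $PD-\Lambda\Gb$ are
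\begin{equation}\label{eqn:modelspec}
2\pi(m+\vartheta_k)-\Lambda\,a',\qquad m\in\mathbb Z,\quad a'\in\mathrm{spec}\big(\Gb|_{V_m}\big).
\end{equation}
For $|\Lambda|\le R$, only boundedly many $m$ contribute to a given bounded interval. Apply Proposition \ref{prop:deviation} with $\alpha=0$, so that $|\mathcal B|=1$. Each $m$ contributes $(1+o(1))N/P$ eigenvalues, and all but $o(N/P)$ of them equal $\rb\,(\Lambda_m-\Lambda)+o(1)$.

Let $C$ be as in Proposition \ref{prop:transfer}, and fix a small $\delta>0$ with $C\delta<\pi$. If $|\Lambda_m|\le R$, apply (\ref{eqn:upper}) with $\delta$ and (\ref{eqn:lower}) with $\delta/(2C)$, both at $\Lambda=\Lambda_m$. This gives
\begin{equation}\label{eqn:cluster}
\mathfrak n(PT_k-\Lambda_m;\delta)=(1+o(1))\,N/P .
\end{equation}
If instead $\Lambda\in[-R,R]$ is at distance at least $\delta$ from every $\Lambda_m$, then (\ref{eqn:upper}) gives
$$
\mathfrak n\big(PT_k-\Lambda;\ \rb\,\delta/(2C)\big)=o(N/P).
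$$
Boundedly many of these intervals cover the set of such $\Lambda$. Since $\delta$ and $R$ are arbitrary, every $\Phi\in\mathcal C_0^\infty(\mathbb R)$ satisfies
$$
\sum_j\Phi(P\lambda_{kj})=\frac NP\Big[\sum_m\Phi(\Lambda_m)+o(1)\Big].
$$
Take $\Phi(\Lambda)=\widehat\chi(-\rb\Lambda)$. By Poisson summation,
$$
\sum_m\widehat\chi\big(-2\pi(m+\vartheta_k)\big)=\sum_le^{2\pi il\vartheta_k}\chi(l).
$$
As $N=6k$, the theorem is proved.
\end{proof}

So far $\vartheta_k$ has mattered only modulo $1$. For the rest of the paper, put $c_0=g_-/(2g_+)$ and choose $\vartheta_k\in[c_0,1+c_0)$. Then
\begin{equation}\label{eqn:negative}
m+\vartheta_k\le c_0\,\vartheta_k\qquad\text{for all }m\le-1 .
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:weyl}]
By (\ref{eqn:cluster}), $\mathcal N_k$ increases by $(6+o(1))k/P$ across an interval of length $2\delta/P$. There $\mathcal W_k$ varies by $O(\delta k/P)$. Since $\delta$ is arbitrary, the first claim follows.

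Let $\Lambda$ be an eigenvalue of $PT_k$ in a fixed bounded set. By (\ref{eqn:upper}) with $\delta=0$, one of the numbers (\ref{eqn:modelspec}) is $o(1)$. If $m\ge0$, then $\Lambda\ge2\pi\vartheta_k/g_+-o(1)$. If $m\le-1$, then $\Lambda\le\pi\vartheta_k/g_++o(1)$ by (\ref{eqn:negative}). So the spectrum of $PT_k$ has a gap of length at least $\pi c_0/g_+-o(1)$ between these two values.
\end{proof}

\section{Proof of Theorem \ref{thm:que}}

\begin{proof}[Proof of Theorem \ref{thm:que}]
Put
$$
a=(1-\alpha)\,\rb+\alpha\,r_\gamma\in[g_-,g_+],\qquad\Lambda=2\pi\vartheta_k/a .
$$
Then $\Lambda$ stays in a compact subset of $(0,+\infty)$. Apply Proposition \ref{prop:deviation} with $m=0$, noting that $|\mathcal B|\le Ck^{2\alpha}$. In view of (\ref{eqn:modelspec}),
$$
\mathfrak n(PD-\Lambda\Gb;\,\Lambda\epsilon_k')\ge c\,k^{1-2\alpha}/\log k .
$$
By (\ref{eqn:lower}), the same lower bound holds for $\mathfrak n(PT_k-\Lambda;\delta_k)$, for some $\delta_k\to0$. This proves statement 1, with
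$$
I_k=\big[(\Lambda-\delta_k)/P,\ (\Lambda+\delta_k)/P\big].
$$

Let $\psi$ be a unit vector in the spectral subspace of $I_k$. All the estimates below are uniform in $\psi$. Set
$$
u=\frac{\mathcal I_k^*B\psi}{\|B\psi\|},\qquad v=e^{-i\Lambda S}u .
$$
By (\ref{eqn:forward}) and (\ref{eqn:normalform}), we have $\|u\|=\|v\|=1+o(1)$ and
\begin{equation}\label{eqn:twoquasi}
\|(PD-\Lambda G)u\|=o(1),\qquad\|(PD-\Lambda\Gb)v\|=o(1).
\end{equation}

\emph{Step 1: a lower bound for $\langle\Gb v,v\rangle$.} Write $v=v_++v_-$, where $v_+$ collects the modes $m\ge0$ of $D$ and $v_-$ the modes $m\le-1$. This splitting is invariant under $PD$ and $\Gb$. For $m\le-1$, (\ref{eqn:negative}) shows that the eigenvalues (\ref{eqn:modelspec}) are at most
$$
2\pi c_0\vartheta_k-2\pi\vartheta_k\,\frac{g_-}{g_+}+o(1)\le-2\pi c_0^2+o(1).
$$
Hence (\ref{eqn:twoquasi}) forces $\|v_-\|=o(1)$. On the modes $m\ge0$ we have $PD\ge2\pi\vartheta_k=\Lambda a$. Therefore
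$$
\Lambda\,\langle\Gb v_+,v_+\rangle=\langle PDv_+,v_+\rangle+o(1)\ge\Lambda a-o(1),
$$
and so
\begin{equation}\label{eqn:step1}
\langle\Gb v,v\rangle\ge a-o(1).
\end{equation}

\emph{Step 2: the virial identity.} By (\ref{eqn:S}), $\langle\Gb u,u\rangle=\langle\Gb v,v\rangle+O(1/P)$, and
$$
[PD-\Lambda G,\,S]=-i\,(G-\Gb)+O(1/P).
$$
The expectation of this commutator in $u$ is $o(1)$, by (\ref{eqn:twoquasi}) and the boundedness of $S$. With (\ref{eqn:step1}), we get
\begin{equation}\label{eqn:step2}
\langle Gu,u\rangle\ge a-o(1).
\end{equation}

\emph{Step 3: back to $M$.} Put $\psi'=B\psi/\|B\psi\|$. Since $\|\mathcal I_k\|\le1$ and $\|\mathcal I_k^*\psi'\|\to1$, we have $\mathcal I_k\mathcal I_k^*\psi'=\psi'+o(1)$. Statement 2 of Proposition \ref{prop:reduction} and (\ref{eqn:product}) now give
$$
\langle Gu,u\rangle=\langle\T(g)\psi',\psi'\rangle+o(1)
=\frac{\langle B\,\T(g)\,B\psi,\psi\rangle}{\langle B^2\psi,\psi\rangle}+o(1)
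=\frac1{\int_M\rho\,|\psi|^2\,\dd V_M}+o(1).
$$
Together with (\ref{eqn:step2}), this is statement 2.
\end{proof}

\section{Proof of Theorem \ref{thm:tube}}

\begin{proof}[Proof of Theorem \ref{thm:tube}]
Let $V$ be so small that $V\cap\Sigma$ has measure less than $\epsilon/2$ for $\dd t\,\dd x$. Consider the defining Hamiltonians such that
\begin{equation}\label{eqn:open}
\rho>\tfrac12\ \text{ on }\Sigma\setminus V,\qquad r_\gamma>\max\{\rb,\,20/\epsilon\},\qquad\mu_f(V\cap\Sigma)<\epsilon .
\end{equation}
These conditions are open for the uniform norm of $\rho|_\Sigma$. To satisfy them, choose a smooth $g=1/\rho\ge1$ which equals $1$ outside $V$, equals $21/\epsilon$ on $\gamma$, and has $\int_\Sigma(g-1)\,\dd t\,\dd x<\epsilon/2$. By Lemma \ref{lem:mixing}, the conditions (\ref{eqn:open}) imply statement 1.

Apply Theorem \ref{thm:que} with $\alpha=1/5$. For large $k$, every orthonormal eigenbasis has at least $c\,k^{3/5}/\log k\ge k^{1/2}$ elements $e_{kj}$ with $\lambda_{kj}\in I_k$, and each of them satisfies
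$$
\int_M\rho\,|e_{kj}|^2\,\dd V_M\le\frac5{r_\gamma}+o(1)\le\frac\epsilon4+o(1).
$$
By compactness, $\rho>1/2$ on $\Omega'\setminus V$ for some neighborhood $\Omega'$ of $\Sigma$. By (\ref{eqn:localize}), the mass of $e_{kj}$ outside $\Omega'$ is $O(1/k)$. Hence its mass outside $V$ is at most $\epsilon/2+o(1)$, and statement 2 follows.
\end{proof}

\begin{thebibliography}{FND}

\bibitem[A]{A} N. Anantharaman, {\em Entropy and the localization of eigenfunctions}, Ann. of Math. \textbf{168} (2008), 435--475

\bibitem[AN]{AN} N. Anantharaman, S. Nonnenmacher, {\em Entropy of semiclassical measures of the Walsh-quantized baker's map}, Ann. Henri Poincar\'e \textbf{8} (2007), 37--74

\bibitem[AD]{AD} M. Artebani, I. Dolgachev, {\em The Hesse pencil of plane cubic curves}, Enseign. Math. \textbf{55} (2009), 235--273

\bibitem[Be]{Be} P. B\'erard, {\em On the wave equation on a compact Riemannian manifold without conjugate points}, Math. Z. \textbf{155} (1977), 249--276

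\bibitem[Bo]{Bo} E. Bogomolny, {\em Semiclassical quantization of multidimensional systems}, Nonlinearity \textbf{5} (1992), 805--866

\bibitem[BD]{BD} F. Bonechi, S. De Bi\`evre, {\em Exponential mixing and $|\ln\hbar|$ time scales in quantized hyperbolic maps on the torus}, Comm. Math. Phys. \textbf{211} (2000), 659--686

\bibitem[BMS]{BMS} M. Bordemann, E. Meinrenken, M. Schlichenmaier, {\em Toeplitz quantization of K\"ahler manifolds and $gl(N)$, $N\to\infty$ limits}, Comm. Math. Phys. \textbf{165} (1994), 281--296

\bibitem[BPU]{BPU} D. Borthwick, T. Paul, A. Uribe, {\em Semiclassical spectral estimates for Toeplitz operators}, Ann. Inst. Fourier \textbf{48} (1998), 1189--1229

\bibitem[Ch]{Ch} L. Charles, {\em Berezin-Toeplitz operators, a semi-classical approach}, Comm. Math. Phys. \textbf{239} (2003), 1--28

\bibitem[CL]{CL} L. Charles, Y. Le Floch, {\em Quantum propagation for Berezin-Toeplitz operators}, arXiv:2009.05279

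\bibitem[DJN]{DJN} S. Dyatlov, L. Jin, S. Nonnenmacher, {\em Control of eigenfunctions on surfaces of variable curvature}, J. Amer. Math. Soc. \textbf{35} (2022), 361--465

\bibitem[EZ]{EZ} M. Eichler, D. Zagier, {\em The theory of Jacobi forms}, Progress in Mathematics \textbf{55}, Birkh\"auser, 1985

\bibitem[EN]{EN} S. Eswarathasan, S. Nonnenmacher, {\em Strong scarring of logarithmic quasimodes}, Ann. Inst. Fourier \textbf{67} (2017), 2307--2347

\bibitem[F]{F} F. Faure, {\em Semi-classical formula beyond the Ehrenfest time in quantum chaos. (I) Trace formula}, Ann. Inst. Fourier \textbf{57} (2007), 2525--2599

\bibitem[FN]{FN} F. Faure, S. Nonnenmacher, {\em On the maximal scarring for quantum cat map eigenstates}, Comm. Math. Phys. \textbf{245} (2004), 201--214

\bibitem[FND]{FND} F. Faure, S. Nonnenmacher, S. De Bi\`evre, {\em Scarred eigenstates for quantum cat maps of minimal periods}, Comm. Math. Phys. \textbf{239} (2003), 449--492

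\bibitem[HB]{HB} J. H. Hannay, M. V. Berry, {\em Quantization of linear maps on a torus -- Fresnel diffraction by a periodic grating}, Physica D \textbf{1} (1980), 267--290

\bibitem[Ha]{Ha} A. Hassell, {\em Ergodic billiards that are not quantum unique ergodic}, Ann. of Math. \textbf{171} (2010), 605--618

\bibitem[I]{I} L. Ioos, {\em Geometric quantization of Hamiltonian flows and the Gutzwiller trace formula}, arXiv:1905.03027

\bibitem[K]{K} D. Kelmer, {\em Scarring on invariant manifolds for perturbed quantized hyperbolic toral automorphisms}, Comm. Math. Phys. \textbf{276} (2007), 381--395

\bibitem[KR]{KR} P. Kurlberg, Z. Rudnick, {\em Hecke theory and equidistribution for the quantization of linear maps of the torus}, Duke Math. J. \textbf{103} (2000), 47--77

\bibitem[MM]{MM} X. Ma, G. Marinescu, {\em Holomorphic Morse inequalities and Bergman kernels}, Progress in Mathematics \textbf{254}, Birkh\"auser, 2007

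\bibitem[Mo]{Mo} J. Moy, {\em A long time Gutzwiller trace formula for perturbations of Schr\"odinger operators near Anosov energy levels}, arXiv:2610.09046

\bibitem[N]{N} S. Nonnenmacher, {\em Quantum ergodicity and semiclassical measures: mathematical results}, arXiv:2606.12098

\bibitem[P]{P} R. Paoletti, {\em Local scaling asymptotics for the Gutzwiller trace formula in Berezin-T\"oplitz quantization}, arXiv preprint, January 2016

\bibitem[PP]{PP} W. Parry, M. Pollicott, {\em Zeta functions and the periodic orbit structure of hyperbolic dynamics}, Ast\'erisque \textbf{187--188} (1990)

\bibitem[Pl]{Pl} J. F. Plante, {\em Anosov flows}, Amer. J. Math. \textbf{94} (1972), 729--754

\bibitem[R]{R} G. Rivi\`ere, {\em Entropy of semiclassical measures in dimension 2}, Duke Math. J. \textbf{155} (2010), 271--336

\bibitem[RS]{RS} Z. Rudnick, P. Sarnak, {\em The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys. \textbf{161} (1994), 195--213

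\bibitem[Si]{Si} K. Sigmund, {\em Generic properties of invariant measures for Axiom A diffeomorphisms}, Invent. Math. \textbf{11} (1970), 99--109

\bibitem[TZ]{TZ} M. Tsujii, Z. Zhang, {\em Smooth mixing Anosov flows in dimension three are exponentially mixing}, Ann. of Math. \textbf{197} (2023), 65--158

\bibitem[T]{T} G. M. Tuynman, {\em Quantization: towards a comparison between methods}, J. Math. Phys. \textbf{28} (1987), 2829--2840

\bibitem[W]{We} A. Weinstein, {\em Asymptotics of eigenvalue clusters for the Laplacian plus a potential}, Duke Math. J. \textbf{44} (1977), 883--892

\bibitem[Z]{Z} S. Zelditch, {\em Index and dynamics of quantized contact transformations}, Ann. Inst. Fourier \textbf{47} (1997), 305--363

\bibitem[ZZ]{ZZ} S. Zelditch, P. Zhou, {\em Pointwise Weyl law for partial Bergman kernels}, in: Algebraic and Analytic Microlocal Analysis, Springer, 2018

\end{thebibliography}
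\end{document}
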